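\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\renewcommand{\k}{\mathfrak k}
\renewcommand{\l}{\mathfrak l}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\renewcommand{\u}{\mathfrak u}
\newcommand{\vv}{\mathfrak v}
\newcommand{\z}{\mathfrak z}
\newcommand{\C}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sS}{\mathsf S}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
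\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\DR}{DR}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}

\title[Non-tempered multiplicities]{Horospherical forms and non-tempered multiplicities in the restriction of unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Branching laws, discrete spectrum, Zuckerman modules, Blattner's formula}
\subjclass[2020]{Primary 22E46; Secondary 17B10, 32C38}

\begin{abstract}
Let $\pi$ be an irreducible unitary representation of a semisimple matrix group $G$, and let $H$ be a reductive subgroup. We assume neither admissibility nor temperedness. We consider cohomologically induced representations of $H$ whose parameter is far from the walls. Under an isolation condition on the infinitesimal character, their multiplicity in the discrete spectrum of $\pi$ equals the dimension of the space of algebraic intertwining operators. For Zuckerman modules of $H$ of generic size, it is the sum of the coefficients of an explicit series of Blattner type. When $\pi=A_\q(\lambda)$ is cohomological and $H$ has a compact Cartan subgroup, this determines the restriction outside a strip along the walls whose width does not depend on $\lambda$. The proof is based on an integral of matrix coefficients over a complex horosphere.
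\end{abstract}
\maketitle

\section*{Introduction}

A branching law describes how an irreducible unitary representation $\pi$ of a group $G$ decomposes under a closed subgroup $H$. For reductive groups, most explicit laws concern admissible restrictions, which are Hilbert sums with finite multiplicities \cite{Ko1}. For discrete series the multiplicities are then given by formulae of Blattner type \cite{GW}, \cite{DV}, or by symplectic reduction \cite{Pa}. Vargas \cite{Va} showed that for a symmetric pair they can be read from the compact branching of the associated subgroup $H_0$. This confirmed, for discrete series, a conjecture made by \O rsted and Speh for Zuckerman modules; see \cite{OS}, \cite{OV}. The discretely decomposable restrictions of Zuckerman modules to symmetric subgroups were determined by Oshima \cite{Os1}.

Much less is known when continuous spectrum is present and the constituents are not tempered. An algebraic intertwining operator need not be bounded, and the integral over $H$ of a product of matrix coefficients may diverge. The published results treat particular families, for instance \cite{SpV}, \cite{Ko2}, \cite{We}. In this note we obtain a formula of Blattner type for an arbitrary $\pi$ and an arbitrary reductive $H$.

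We first set up notation. Let $G$ be a connected semisimple matrix group, with complexification $G_\C$, Cartan involution $\theta$ and maximal compact subgroup $K$. German letters denote complexified Lie algebras, $\g=\k+\p$, and the subscript $\mathbb R$ indicates real forms. The compact form of $G_\C$ with Lie algebra $\k_\mathbb R+i\p_\mathbb R$ is $G_u$. Inner products of weights come from the Killing form of $\g$. Let $H$ be the identity component of a $\theta$-stable algebraic subgroup, and put $L=H\cap K$. The center of $\cU(\h)$ is $\cZ(\h)$. For irreducible unitary representations $\pi$ of $G$ and $\sigma$ of $H$, we write $\pi_K$, $\sigma_L$ for their Harish-Chandra modules, and
$$m(\pi,\sigma)=\dim\Hom_H(\sigma,\pi)$$
for the multiplicity of $\sigma$ in the discrete spectrum. All dimensions are taken in $\{0,1,\dots,\infty\}$.

\smallskip\noindent
(0.1) Let $\rr=\m+\u$ be a $\theta$-stable parabolic subalgebra of $\h$, defined by an element of $i\l_\mathbb R$. Let $M$ be its Levi subgroup and $\bar\u$ the opposite nilradical. We put
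$$\vv=\u\cap\p,\qquad R=\dim\vv,\qquad \z=\l\cap(\text{center of }\m).$$
We fix a maximal torus of $M\cap L$ and a positive system $\Delta^+(\l)\supset\Delta(\u\cap\l)$. The sum of the weights of $\vv$ is $2\rho(\vv)$. Let $(\delta,V_\delta)$ be an irreducible representation of $M\cap L$. We write its highest weight as $\omega=\mu+\omega'$, with $\mu\in i\z_\mathbb R^*$ and $\omega'$ orthogonal to $\z^*$. We call $\delta$ \emph{$c$-deep} if
$$(\mu,\alpha)\ge c\,(1+|\omega'|)\quad\text{for all }\alpha\in\Delta(\u).$$

\smallskip\noindent
(0.2) Let $\mathfrak j$ be a $\theta$-stable Cartan subalgebra of $\m$. An infinitesimal character $\chi_\Lambda$ of $\h$, with $\Lambda\in\mathfrak j^*$, is \emph{good for $\mu$} if $\Lambda|_\z=\mu+\rho(\u)$ and $\RE(\Lambda,\alpha)>0$ for all $\alpha\in\Delta(\u,\mathfrak j)$. Let $Z$ be an irreducible unitary representation of $M$ with infinitesimal character $\Lambda-\rho(\u)$, for such a $\Lambda$. Cohomological induction yields an irreducible unitary representation $\mathcal R(Z)$ of $H$ with infinitesimal character $\chi_\Lambda$ \cite{KV}. For a character $Z=\C_\mu$ this is $A_\rr(\mu)$, which is not tempered unless $[M,M]$ is compact.

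\begin{thm}
There is a constant $c$, depending only on $(G,H)$, with the following property. Let $\pi$ be an irreducible unitary representation of $G$. Let $\sigma=\mathcal R(Z)$ be as in (0.2), where $Z$ contains a $c$-deep $(M\cap L)$-type. Assume that $\Lambda$ is an isolated point of
$$\{\Lambda'\in\mathfrak j^*:\ \Lambda'|_\z=\Lambda|_\z,\ \ \chi_{\Lambda'}(\operatorname{Ann}_{\cZ(\h)}\pi_K)=0\}.$$
Then
$$m(\pi,\sigma)=\dim\Hom_{\h,L}(\pi_K,\sigma_L).$$
When this number is finite, every $(\h,L)$-map $\pi_K\to\sigma_L$ is bounded for the Hilbert norms.
\end{thm}

The isolation condition serves to exclude the members of the continuous spectrum. The zero set of $\operatorname{Ann}_{\cZ(\h)}\pi_K$ is a union of affine subspaces \cite{Ki}, so the condition is one of linear algebra. It is not needed in the next two theorems.

\smallskip\noindent
(0.3) Fix a $K$-stable good filtration of $\pi_K$ that starts in degree zero, and put $\Xi_\pi(t)=\sum_k t^k\operatorname{ch}(\gr_k\pi_K)$. We define the power series $\sM_\delta(t)$ to be the coefficient of $e^{\omega+2\rho(\vv)}$ in
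$$\Xi_\pi(t)|_L\ \prod_{\alpha\in\Delta(\vv)}(1-te^{\alpha})\prod_{\alpha\in\Delta^+(\l)}(1-e^{-\alpha}).$$
Let $AV(\pi)\subset\p$ be the associated variety and $\operatorname{pr}:\g\to\h$ the orthogonal projection.

\begin{thm}
Let $\pi$ be an irreducible unitary representation of $G$. Assume that $M$ has compact center, and that the $H_\C$-orbits in $\operatorname{pr}(G_\C\cdot AV(\pi))$ have dimension at most $2\dim\u$. Then there is a constant $c$, depending also on $\pi$ and its filtration, with the following property. Let $Z$ be a finite dimensional irreducible unitary representation of $M$ whose restriction $\delta$ to $M\cap L$ is $c$-deep. Then the coefficients of $\sM_\delta(t)$ are nonnegative integers, and
$$m(\pi,\mathcal R(Z))=\dim\Hom_{\h,L}(\pi_K,\mathcal R(Z)_L)=\sM_\delta(1).$$
In particular, the multiplicity is finite if and only if $\sM_\delta(t)$ is a polynomial.
\end{thm}

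\noindent
(0.4) For the unitary representations with nonzero cohomology \cite{VZ} we can say more. Let $\q$ be a $\theta$-stable parabolic subalgebra of $\g$ with nilradical $\n$. Let $\lambda$ be a $\theta$-fixed character of $\q$ which is a dominant integral weight of $G_\C$, and let $\pi=A_\q(\lambda)$. This module has a filtration whose graded character is given by Blattner's formula,
$$\Xi_\pi(t)=\sum_{w\in W_K}w\left(\frac{e^{\lambda+2\rho(\n\cap\p)}}{\prod_{\alpha\in\Delta^+(\k)}(1-e^{-\alpha})\prod_{\beta\in\Delta(\n\cap\p)}(1-te^{\beta})}\right).$$
Consider the irreducible finite dimensional $G_\C$-modules which contain a $\q$-stable line. Let $\m_0$ be the Levi subalgebra of $\h$ whose roots are those orthogonal to the highest weights of all their $H_\C$-constituents.

\begin{thm}
There are constants $c,c'$, depending only on $(G,H)$, such that the following holds for every $\pi=A_\q(\lambda)$ as in (0.4).

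a) If $M$ has compact center and $\dim\m\le\dim\m_0$, the conclusion of Theorem 2 holds with the constant $c$.

b) Assume that $H$ has a compact Cartan subgroup. Then
$$res_H(A_\q(\lambda))=\sum_{(\rr,\mu)}\sM_\mu(1)\,A_\rr(\mu)\ \oplus\ \pi'.$$
The Hilbert sum runs over the $L$-conjugacy classes of pairs in which $\m$ is $H_\C$-conjugate to $\m_0$ and $\mu$ is a $c$-deep character of $M$. Almost every constituent of $\pi'$ has infinitesimal character $\rho(\m_0)+\nu$, where $\nu$ is orthogonal to the roots of $\m_0$ and $|\RE(\nu,\alpha)|<c'$ for some root $\alpha$ outside $\m_0$.
\end{thm}

Taking the constant term of $\sM_\delta(t)$ we obtain:

\begin{cor}
In the setting of Theorem 3 a), the multiplicity of $\mathcal R(Z)$ in $A_\q(\lambda)$ is at least the multiplicity of its lowest $L$-type in the lowest $K$-type of $A_\q(\lambda)$.
\end{cor}

The factor $\prod(1-te^\alpha)$ plays the role of the deletion of the noncompact roots of $\h$ from the partition function, which is what produces $H_0$ in \cite{Va}. The variable $t$ makes this operation meaningful without admissibility. We do not determine $\pi'$, which contains the continuous spectrum and the discrete constituents near the walls. We make no attempt to optimize the constants.

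The main tool is a bounded form on one $L$-type of $\pi$, obtained by integration over the complex horosphere $\exp\vv$. It replaces the integral over $H$ that is used for tempered representations, as in \cite{SaV}. Several ideas come from earlier work. The passage from matrix coefficients to functions on $G_\C$ is Flensted-Jensen's duality \cite{FJ}; see also \cite{Su}. The description of invariant forms as integrals of Kashiwara's pairings \cite{Ka} is due to Schmid and Vilonen \cite{SV}; see also \cite{DaV}. Lemma 3 is a version of the classical extremal projector. Section 5 uses Teleman's method \cite{Te}. The passage from a) to b) in Theorem 3 follows an idea of Harris and Oshima \cite{HO} for $L^2(G/H)$.

In section 1 we define the form. Sections 2 and 3 prove its nondegeneracy, and section 4 deduces Theorem 1. In section 5 we compute the algebraic multiplicity, and in section 6 we prove Theorems 2 and 3. Section 7 contains an example.

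\section{Description of the horospherical form}

From now on $\delta$ is $c$-deep, and $c$ will be enlarged finitely many times. There are finitely many $L$-conjugacy classes of $\rr$, so dependence on $\rr$ is harmless. We put
$$U=\exp\u,\quad U_L=\exp(\u\cap\l),\quad S=(M\cap L)_\C\,U,\quad P=(M\cap L)_\C\,U_L .$$
Thus $P$ is a parabolic subgroup of $L_\C$. We let $U$ act trivially on $V_\delta$. With $\zeta=2\rho(\u)\in i\z_\mathbb R^*$, we may write
$$\mu=n\zeta+\mu_1,\qquad n\ge\epsilon c(1+|\omega'|),\eqno(1.1)$$
where $n$ and $\mu_1$ are rational, $(\mu_1,\alpha)\ge0$ for $\alpha\in\Delta(\u)$, and $\epsilon>0$ depends only on $\rr$.

For an $L$-finite module $V$, let
$$C^j(V)=V_\delta\otimes\Hom_P(V_\delta\otimes\Lambda^j\vv,V)$$
be the $\delta$-isotypic component of $\Hom_{U_L}(\Lambda^j\vv,V)$. For an $(\h,L)$-module these spaces form the $\delta$-component of the relative cochain complex of $(\u,\u\cap\l)$. We put
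$$E(V)=C^R(V)/dC^{R-1}(V).$$
We regard $C^R(V)$ as a subspace of $V$. It is nonzero exactly when $V$ contains the $L$-type of highest weight $\omega+2\rho(\vv)$.

\begin{lem}
We have $\Ext^i_P(V_\delta\otimes\Lambda^j\vv,V)=0$ for $i>0$. Hence each $C^j$ is exact, $E$ is right exact, and $E(V)$ is the $\delta$-isotypic component of $H^R(\u,V)$.
\end{lem}

\begin{proof}
By Kostant's theorem, a highest weight $\gamma$ of $H^i(\u\cap\l,V)$ with $i>0$ satisfies $(\gamma+\rho_L,\alpha)<0$ for some $\alpha\in\Delta(\u\cap\l)$. For large $c$, no highest weight of $V_\delta\otimes\Lambda^j\vv$ does. This gives the vanishing. The last assertion follows from the Hochschild--Serre spectral sequence for $\u\cap\l\subset\u$.
\end{proof}

By the Casselman--Osborne theorem \cite{KV}, $\cZ(\h)$ acts on $E(V)$ through the Harish-Chandra map $\cZ(\h)\to\cZ(\m)$.

\smallskip\noindent
(1.2) If $Z$ is as in (0.2) and contains $\delta$, then $E(\mathcal R(Z)_L)$ is isomorphic to the $\delta$-isotypic component of $Z$. Indeed, by Blattner's formula and the bottom layer theorem \cite[Ch.~V]{KV}, every $L$-type $\gamma$ of $\mathcal R(Z)$ satisfies $(\gamma,\zeta)\ge(\mu+2\rho(\vv),\zeta)$, and the $L$-type $\omega+2\rho(\vv)$ occurs as often as $\delta$ occurs in $Z$. The first fact gives $C^{R-1}=0$, and the second computes $C^R$.

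\smallskip
By Mostow's decomposition \cite{Mos}, for $y\in\vv$ we may write uniquely
$$\exp y=k(y)\,a(y)\,l(y),\qquad k(y)\in G_u\cap H_\C,\quad a(y)\in\exp(\p_\mathbb R\cap\h),\quad l(y)\in\exp(i\l_\mathbb R).$$
Applying $\theta$ we get $a(-y)=a(y)^{-1}$ and $l(-y)=l(y)$. Let $o$ be the base point of the nonpositively curved space $G_u\backslash G_\C$. Then $o\,l(y)$ is the midpoint of $o\exp y$ and $o\exp(-y)$. It is also the orthogonal projection of $o\exp y$ on the totally geodesic submanifold $oK_\C$.

\begin{lem}
Let $A$ be a finite dimensional $P$-module and $N>0$. If $c$ is large in terms of $A$ and $N$, then for every $P$-map $\phi$ from $V_\delta\otimes A$ to a unitary $L$-finite module,
$$\|l(y)\phi\|\le C_\delta\,\|\phi\|\,(1+|y|)^{-N}.$$
\end{lem}

\begin{proof}
Write $l(y)\in L\exp(x)u$, with $x\in i(\m\cap\l)_\mathbb R$ and $u\in U_L$. The distance from $o$ to $o\,l(y)$ is $O(\log(2+|y|))$, and so is $|x|$. The element $\exp(x)u$ has polynomial growth on $A$. Its norm on $V_\delta$ is at most $e^{\mu(x)+|\omega'||x|}$.

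Let $\nu\in i\z_\mathbb R^*$ be dominant and integral for $H_\C$, and let $v_\nu$ be a unit highest weight vector. It is fixed by $U$, and $\|l(y)v_\nu\|=e^{\nu(x)}$. Since $\exp(\pm y)$ fix $v_\nu$, we have $\|a(y)^{\pm1}l(y)v_\nu\|=1$. The operator $a(y)$ is selfadjoint, so the Cauchy--Schwarz inequality gives $\nu(x)\le0$. Hence $\mu(x)\le n\zeta(x)$. In view of (1.1), it suffices to show that $\zeta(x)\le C-\epsilon'\log|y|$ for large $y$.

The function $f(og)=|\zeta|^{-1}\log\|gv_\zeta\|$ is $1$-Lipschitz on $oH_\C$. Regard $\zeta$ as an element of $i\z_\mathbb R$ and put $h_r=\exp(-r\zeta/|\zeta|)$. This element contracts $\vv$ exponentially in $r$. Thus, for $r=C\log(2+|y|)$, the points $p_\pm=o\,h_r\exp(\pm y)$ are within distance $1$ of each other. We have $f(p_+)=-r$, and $p_+$ is within $r+1$ of both points $o\exp(\pm y)$. The distance $\Delta$ between these two points is at least a fixed multiple of $\log|y|$. By the midpoint inequality in nonpositive curvature,
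$$\operatorname{dist}(o\,l(y),p_+)^2\le(r+1)^2-\Delta^2/4 .$$
Therefore $\zeta(x)/|\zeta|=f(o\,l(y))\le1-\Delta^2/(8r+8)$, as required.
\end{proof}

Let $\pi$ be an irreducible unitary representation of $G$. The \emph{horospherical form} on $C^R(\pi_K)$ is
$$B(v,w)=\int_\vv\big\langle\pi(a(y)^2)\,l(y)v,\ l(y)w\big\rangle\,dy .\eqno(1.3)$$
By Lemma 2, $B(v,w)=\langle v,\mathbf Bw\rangle$ for a bounded operator $\mathbf B$ on the Hilbert completion of $C^R(\pi_K)$. The integrand involves only the action of $H$. Hence $\mathbf B$ commutes with every bounded operator that commutes with $\pi(H)$.

\section{More on the $\u$-cohomology}

The exponential map identifies $\vv$ with $Y=S/P$. Let $V$ be a $(\g,K)$-module. The algebraic sections of $S\times_PV$ are the maps $f:S\to V$ with $f(sp)=p^{-1}f(s)$. They carry a flat connection and a commuting action of $\g$,
$$\nabla_xf=R_xf+xf\quad(x\in\mathfrak s),\qquad (x\cdot f)(s)=(\Ad(s^{-1})x)f(s)\quad(x\in\g),$$
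where $R_x$ is the right derivative. Let $\DR^\bullet(V)$ be the algebraic de Rham complex and $N^\bullet(V)$ its cohomology. The group $S$ acts by left translations, and this action commutes with that of $\cZ(\h)$. The $\delta$-component of the $U$-invariant forms is $C^\bullet(V)$. If $L_x$ is the derivative of the left translations, Cartan's formula reads
$$x\cdot f=L_xf+d\iota_xf+\iota_xdf\qquad(x\in\mathfrak s).\eqno(2.1)$$
Hence each $N^j(V)$ is a $(\g,S)$-module. In what follows, the subscript $\delta$ denotes an isotypic component, and the subscript $\chi$ denotes localization at $\ker\chi\subset\cZ(\h)$.

\begin{lem}
Let $\chi=\chi_\Lambda$ be good for $\mu$ and let $N$ be an $(\h,S)$-module. Then the map $(N^\u)_{\delta,\chi}\to(N/\bar\u N)_{\delta,\chi}$ is bijective, and $\Ext^i_S(V_\delta,N)_\chi=0$ for $i>0$.
\end{lem}

\begin{proof}
Grade $\cU(\u)=\bigoplus_{k\ge0}A_k$ by a cocharacter in $\z$ which is positive on $\u$. Let $v\in N_\delta$ be killed by $A_k$ for $k>k_0$. Let $\Omega\in\cZ(\h)$ be the element with $\chi_{\Lambda'}(\Omega)=(\Lambda',\Lambda')$. Consider
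$$\prod_{0<k\le k_0}\ \prod_{\beta\in\Delta(A_k)}\big(\Omega-(\Lambda'+\beta,\Lambda'+\beta)\big)=\sum_j\Omega^jc_j(\Lambda'),$$
where the $\mathfrak j$-weights $\beta$ are counted with multiplicity. The $c_j$ are $W_\m$-invariant polynomials. We regard them as elements of $\cZ(\m)$, with the shift by $\rho(\u)$, and put $e=\sum_j\Omega^jc_j\in\cU(\h)$.

We claim that $ev\in N^\u$. Let $W=\cU(\m)v$. The module
$$\cU(\h)\otimes_{\cU(\rr)}\big((\cU(\u)/A_{>k_0})\otimes W\big)$$
maps to $N$. It has the $\h$-endomorphism $\tilde e=\sum\Omega^j\tilde c_j$, where $\tilde c_j$ acts on the factor $W$. The submodule induced from the positive degrees has a filtration whose quotients are induced from $A_k\otimes W$, $0<k\le k_0$. By Kostant's theorem on tensor products \cite{Kos}, the $k$-th factor of $\tilde e$ kills the $k$-th quotient. So $\tilde e$ kills $\u v$, and the claim follows.

On $N^\u$ and on $N/\bar\u N$ the element $e$ acts as
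$$e_0=\prod_{k,\beta}\big(-2(\Lambda',\beta)-(\beta,\beta)\big)\in\cZ(\m).$$
This polynomial does not vanish at $\Lambda$, because $\RE(\Lambda,\beta)>0$.

Next, if $w\Lambda$ and $\Lambda$ agree on $\z$, then $w\in W_\m$. To see this, choose positive roots so that $\RE\Lambda$ is dominant, and change $w$ by $W_\m$ so that $w\RE\Lambda$ is dominant for $\m$. The difference $\RE\Lambda-w\RE\Lambda$ is a nonnegative combination of simple roots, and these lie in $\m$. Hence $w\RE\Lambda$ is dominant. So $w$ fixes $\RE\Lambda$, and therefore lies in $W_\m$.

Since $\cZ(\m)$ is finite over $\cZ(\h)$, it follows that $e_0$ is invertible on the localization at $\chi$ of any $\cZ(\m)$-module of $\z$-weight $\mu$. This proves surjectivity. For injectivity, let $v\in N^\u_\delta$ lie in $\bar\u N$. Write $v=\sum\bar x_iv_i$, where the $\z$-weight of $v_i$ is larger than $\mu$. Taking $k_0$ large, we may suppose that $A_{>k_0}$ kills the vector $\sum\bar x_i\otimes v_i$ of $N'=\cU(\h)\otimes_{\cU(\rr)}\sum_i\cU(\rr)v_i$. The module $N'$ has a finite filtration whose quotients are induced from $\m$-modules $W'$ of weight larger than $\mu$. On $N^\u$ we must show that $v$ is killed by an element which is invertible at $\chi$. Filter $\sum_i\cU(\h)v_i$ by the images of these submodules. It suffices to treat a $\u$-invariant vector of weight $\mu$ in a quotient of one induced module. The weight $\mu$ part of that quotient is a quotient of $A_k^*\otimes W'$ with $k>0$, and $\Omega$ acts on it through $\cZ(\m)$ acting on $W'$. If $W''$ is the $\m$-submodule of $\u$-invariant vectors there, the adjoint map and Kostant's theorem show that $\prod_{\beta\in\Delta(A_k)}(\Omega-(\Lambda'+\beta,\Lambda'+\beta))$ vanishes on $W''$; here $\Lambda'$ refers to the action of $\cZ(\m)$ on the weight $\mu$ part. This operator is a factor of $e_0$. Hence a power of $e_0$ kills $v$, which proves injectivity.

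The functor $N\mapsto(N^\u)_{\delta,\chi}$ is therefore exact. Injective $(\h,S)$-modules are injective $S$-modules, because the forgetful functor has an exact left adjoint. So the derived functors of this exact functor are $V_\delta\otimes\Ext^i_S(V_\delta,N)_\chi$, and they vanish for $i>0$.
\end{proof}

Since $Y$ is affine, Shapiro's lemma and Lemma 1 give $\Ext^i_S(V_\delta,\DR^j(V))=0$ for $i>0$. We obtain a spectral sequence of $\cZ(\h)$-modules
$$V_\delta\otimes\Ext^i_S(V_\delta,N^j(V))\Longrightarrow H^{i+j}(C^\bullet(V)).$$
After localization it collapses by Lemma 3. Thus, for $\chi$ good for $\mu$, the natural maps
$$E(V)_\chi\longrightarrow(N^R(V)^\u)_{\delta,\chi}\longrightarrow\big(N^R(V)/\bar\u N^R(V)\big)_{\delta,\chi}\quad\text{are bijective.}\eqno(2.2)$$

\section{Nondegeneracy of the horospherical form}

\begin{pro}
If $c$ is large in terms of $(G,H)$, the following holds for every irreducible unitary $\pi$.

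a) $B(v,d\phi)=0$ for all $v\in C^R(\pi_K)$ and $\phi\in C^{R-1}(\pi_K)$.

b) Let $\chi$ be good for $\mu$. If the class of $w\in C^R(\pi_K)$ in $E(\pi_K)$ is a nonzero $\chi$-eigenvector, then $B(\cdot,w)\ne0$.
\end{pro}

The proof occupies this section. We use the following facts on Kashiwara's Hermitian duality \cite{Ka}, \cite[Ch.~VII]{Bj}, \cite[Ch.~12]{Mo}.

\smallskip\noindent
(3.1) For a regular holonomic $\cD$-module $\cK$, the complex conjugate $\cK^h$ of the sheaf of $\cD$-linear maps from $\cK$ to distributions is regular holonomic, and $\cK^{hh}=\cK$. A sesquilinear pairing of $\cK$ and $\cK'$ with values in distributions is \emph{perfect} if it identifies $\cK'$ with $\cK^h$. The pull-back of a perfect pairing by a submersion is perfect.

\smallskip\noindent
(3.2) Let $p$ be a projection with smooth projective fiber. A perfect pairing of $\cK$ and $\cK'$ induces a perfect pairing of $\mathcal H^0p_+\cK$ and $\mathcal H^0p_+\cK'$. On classes of relative forms of top degree it is, up to a constant, integration along the fiber.

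\smallskip
Let $\cB$ be the flag variety of $\g$. We write $\pi_K=\Gamma(\cB,\cM)$, where $\cM$ is an irreducible $K_\C$-equivariant $\cD_\eta$-module and $\RE\eta$ is dominant. The module $\cM$ is regular holonomic, and $\Gamma$ is exact. The statements (3.1) and (3.2) are local on $\cB$, so they apply to twisted modules. The dual $\cM^h$ is a $K_\C$-equivariant $\cD_{\bar\eta}$-module. Pairings take values in the distribution sections of a $G_\C$-equivariant smooth line bundle. The dual density bundle has a nowhere vanishing $G_u$-invariant section $\mathbf 1$, and we write $\int_\cB T$ for the value of $T$ on $\mathbf 1$.

\begin{lem}
Let $\psi$ be a nonzero $\cD_\eta$-linear map from a coherent $\cD_\eta$-module $\cK$ to distributions. Then $\int_\cB\psi(v)\ne0$ for some $v\in\Gamma(\cB,\cK)$.
\end{lem}

\begin{proof}
The module $\cK$ is a quotient of a sum of modules $\cD_\eta\otimes_{\mathcal O}\mathcal A$, with $\mathcal A$ a homogeneous line bundle. So we may assume $\cK=\cD_\eta\otimes\mathcal A$. Then $\psi$ is given by a nonzero distribution $T$, and $\int_\cB\psi(v)=T(v^t\mathbf 1)$, where $v^t$ is the transposed operator. It suffices to show that the sections $v^t\mathbf 1$ are dense.

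Let $\mathrm B\supset\mathrm T$ be a Borel subgroup and a maximal torus of $G_\C$, with $\mathrm T\cap G_u$ maximal compact in $\mathrm T$. The fiber of $\cK$ for its right $\mathcal O$-module structure is a Verma module twisted by the fiber of $\mathcal A$. This Verma module is the space of sections of an irreducible $\cD_\eta$-module supported at a point, so it is irreducible. It is therefore isomorphic to the dual Verma module. Hence the fiber, as a $\mathrm B$-module, is coinduced from $\mathrm T$ by the projection onto its highest weight. By induction in stages, this projection identifies $\Gamma(\cB,\cK)$ with the space of all $G_u$-finite sections of a line bundle on $\cB$. The value of $v^t\mathbf 1$ at the base point defines a $(\mathrm T\cap G_u)$-equivariant functional on the fiber which is nonzero on the highest weight. So it is this projection, and the lemma follows.
\end{proof}

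Let $\sS$ be the pairing of $\cM$ and $\cM^h$. By Lemma 4, $\int_\cB\sS$ is a nondegenerate pairing of their global sections, and it is invariant under the Lie algebra of $G_u$. Since $\pi$ is unitary, we may identify $\Gamma(\cB,\cM^h)$ with the twist $\pi_K^\theta$ in such a way that $\int_\cB\sS(v,w)=\langle v,w\rangle$. We claim that
$$\int_\cB(kal)_*\sS(v,w)=\langle\pi(a^2)lv,lw\rangle\qquad(k\in G_u,\ a\in\exp\p_\mathbb R,\ l\in K_\C).\eqno(3.3)$$
By equivariance we may take $k=l=1$ and $a=\exp(rx)$. Both sides are analytic in $r\in\mathbb R$. The element $x$ acts on $\pi^\theta_K$ by $-\pi(x)$, and $\pi(x)$ is skew. So the $j$-th derivative of either side at $r=0$ is $\langle\pi(2x)^jv,w\rangle$. This proves (3.3).

We choose a smooth projective compactification $\bar Y$ of $Y=\vv$ whose boundary $D$ is a divisor with simple normal crossings. We require that $y\mapsto\exp y$ extend to a morphism from $\bar Y$ to the wonderful compactification \cite{DP} of $G_{ad}/G_{ad}^\theta$, where $G_{ad}$ is the adjoint group of $G_\C$. Let $\varrho$ be the norm of the canonical section of $\mathcal O(D)$ for a smooth metric. These choices do not depend on $\pi$ or $\delta$. For functions $f,w$ on $\vv$ with values in $\pi_K$, $\pi_K^\theta$ we put
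$$T_s(f,w)=\varrho(y)^{2s}\,(\exp y)_*\sS(f(y),w(y)).$$

\begin{lem}
Let $f,w$ be meromorphic near a point of $\bar Y$, with poles along $D$ and with values in finite dimensional subspaces. Assume that $\|l(y)w(y)\|$ is bounded. Then the distribution $T_s(f,w)$ on $\bar Y\times\cB$, defined over a neighborhood of that point for $\RE s\gg0$, extends holomorphically to a neighborhood of $\RE s\ge0$.
\end{lem}

\begin{proof}
Let $t_1\cdots t_r=0$ be a local equation of $D$, and let $\g=\k+\mathfrak a+\n_0$ be an Iwasawa decomposition. We use the local structure of the wonderful compactification, and the fact that $\exp\mathfrak a$ meets every component of $G_{ad}^\theta$ \cite{KR}. After a substitution $t_i\mapsto t_i^m$ they give
$$\exp y=g(t)\,a_t\,\kappa(t),\qquad a_t=\beta_1(t_1)\cdots\beta_r(t_r).$$
Here $g$ is holomorphic with values in $G_\C$, the map $\kappa$ is meromorphic with values in $K_\C$, and the $\beta_i$ are cocharacters in $\mathfrak a$ with nonnegative weights on $\n_0$.

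The points $o\exp y$ and $o\,a_t\kappa$ are at bounded distance. So are their projections $o\,l(y)$ and $o\kappa$ on $oK_\C$. Hence $\kappa w$ is bounded, and therefore holomorphic, while $\kappa f$ is meromorphic. We absorb $g(t)$, the holomorphic coefficients and the smooth factor of $\varrho^{2s}$ into the test function $\varphi$. It remains to consider
$$I(v',\mathbf n,\varphi)=\int\prod_{i\le r}|t_i|^{2ms-2}\,t_i^{p_i}\,\bar t_i^{\,n_i}\ \big(a_{t*}\sS(v,v')\big)(\varphi(t,s))\,dt\,d\bar t,$$
where $v\in\pi_K$ and $p_i\in\mathbb Z$ are fixed, and $n_i\ge1$. We let $v'$ range over a finite dimensional subspace $V_0$ that generates $V=\pi_K^\theta$ over $\cU(\n_0)$.

The matrix coefficients of $V$ are bounded, and its leading exponents are the minimal $\mathfrak a$-weights of $V/\n_0V$ \cite{Mi}, \cite{CM}. Hence all these weights have nonnegative real part on $\beta_i$. Let $\n_i\subset\n_0$ be the sum of the positive eigenspaces of $\beta_i$. The quotient $V/\n_iV$ is a Harish-Chandra module for the centralizer of $\beta_i$. By Casselman's nonvanishing theorem, each eigenvalue of $\beta_i$ on it occurs on $V/\n_0V$. So there is a polynomial $b_i$, whose roots have nonnegative real part, such that
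$$b_i(\beta_i)V_0\subset\n_i\,\cU(\n_0)V_0 .$$

Applying $\bar t_i\partial/\partial\bar t_i$ to $a_{t*}\sS(v,v')$ replaces $v'$ by $\beta_iv'$. If $u\in\cU(\n_0)$ has weight $\alpha$, then
$$a_{t*}\sS(v,uv')=\overline{a_t^\alpha}\ \bar u\ a_{t*}\sS(v,v').$$
Integration by parts now shows that $\bar b_i(-ms-n_i)\,I(v',\mathbf n,\varphi)$ is a finite sum of integrals $I(v'',\mathbf n',\varphi')$ with $v''\in V_0$, $\mathbf n'\ge\mathbf n$ and $n_i'>n_i$. The factor $\bar b_i(-ms-n_i)$ has no zero in $\RE s>-1/m$. For $v''\in V_0$, the distributions $a_{t*}\sS(v,v'')$ grow at most like a fixed power of $|t_1\cdots t_r|^{-1}$. So after finitely many steps all the integrals converge absolutely for $\RE s>-1/m$.
\end{proof}

\begin{proof}[Proof of Proposition 1]
The complexes $C^\bullet(\pi_K)$ and $C^\bullet(\pi_K^\theta)$ differ only in the sign of $d$, and we identify their terms. Call a form in $\DR^\bullet(\pi^\theta_K)$ \emph{small} if its coefficients $w_0$, in local holomorphic frames on $\bar Y$, satisfy $\|l(y)w_0(y)\|=O(\varrho)$. The Maurer--Cartan form and the vector fields of $\mathfrak s$ have poles of fixed order along $D$, and $|y|^{-1}=O(\varrho^\epsilon)$ near $D$ for some $\epsilon>0$. So by Lemma 2, if $c$ is large in terms of $(G,H)$, every $\phi\in C^j$ and every $\iota_x\phi$, $x\in\mathfrak s$, is small.

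We extend $T_s$ to forms. For $w\in C^R$ and $f\in\DR^R(\pi_K)$, Lemma 5 allows us to define
$$\ell_w(f)=\int_{\bar Y}\int_\cB T_s(f,w)\Big|_{s=0}.$$
By (3.3) and dominated convergence, $\ell_w(v)$ is a fixed nonzero multiple of $B(v,w)$ for $v\in C^R(\pi_K)$.

Let $\phi$ be a small form of degree $R-1$. For $\RE s\gg0$, Stokes' theorem gives
$$\iint T_s(f,d\phi)=\pm s\iint T_s(f,\partial\log\varrho^2\wedge\phi).$$
The form $\partial\log\varrho^2$ is a smooth form plus $\sum dt_i/t_i$. So Lemma 5 applies to the integral on the right, and the left side vanishes at $s=0$. This proves a). In the same way $\ell_w$ vanishes on exact forms, so it is a functional on $N=N^R(\pi_K)$.

Since $\int_\cB$ is $G_u$-invariant, the action of $\cU(\g)$ on $f$ may be transposed to $w$. The conjugation of the compact form exchanges $\u$ and $\bar\u$. By (2.1) and the previous paragraph, $\ell_w$ vanishes on $\bar\u N$ and on all the $(M\cap L)$-types of $N$ other than $\delta$.

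Now let $w$ be as in b). Let $z\mapsto z^*$ be the formal adjoint for $H$, and put $\chi^*(z)=\overline{\chi(z^*)}$. Since $\pi(z^*)w-\chi(z^*)w$ lies in $dC^{R-1}$, we have $\ell_w(zf)=\chi^*(z)\ell_w(f)$ for $z\in\cZ(\h)$. The characters $\chi\circ\theta$ and $\chi^*$ correspond to $\theta\Lambda$ and $\theta\bar\Lambda$, where the bar changes the sign of the imaginary part. Both are good for $\mu$. So $\ell_w$ is a functional on $(N/\bar\u N)_{\delta,\chi^*}$. By (2.2), it is determined by its values on $C^R(\pi_K)$. It remains to show that $\ell_w\ne0$.

Let $\widetilde\cM$ and $\widetilde{\cM^h}$ be the pull-backs of $\cM$ and $\cM^h$ under the map $Y\times\cB\to\cB$, $(y,b)\mapsto\exp(-y)b$. They are regular holonomic and perfectly paired by (3.1). Let $j:Y\times\cB\to\bar Y\times\cB$ be the inclusion, $p$ the projection to $\cB$, and $\cK=j_*\widetilde\cM$. Since $Y$ is affine and $\Gamma$ is exact,
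$$\Gamma(\cB,\mathcal H^0p_+\cK)=N,\qquad \Gamma(\cB,\mathcal H^0p_+j_*\widetilde{\cM^h})=N^R(\pi_K^\theta).$$

The module $\cM$ is generated by its global sections, and differential operators along $\cB$ commute with $\varrho^{2s}$. So Lemma 5 shows that $T_s(f,w)$ is holomorphic at $s=0$ for every local section $f$ of $\cK$. The map $f\mapsto T_0(f,w)$ is $\cD$-linear, because differentiation of $\varrho^{2s}$ produces a factor $s$ and a pole, and poles are allowed in $f$. Thus it defines a global section $\hat w$ of $\Omega^R_{\bar Y}\otimes\cK^h$ which restricts to $w$ over $Y$.

By regularity and GAGA, $\cK^h$ and $\hat w$ are algebraic, and restriction gives a morphism $\cK^h\to j_*\widetilde{\cM^h}$. It sends the class of $\hat w$ in $\Gamma(\cB,\mathcal H^0p_+\cK^h)$ to the class of $w$ in $N^R(\pi^\theta_K)$. The latter class is nonzero, by (2.2) for $\chi\circ\theta$. So the class of $\hat w$ is nonzero. By (3.2), pairing with it is a nonzero map from $\mathcal H^0p_+\cK$ to distributions. Lemma 4 now gives $\ell_w\ne0$.
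\end{proof}

\section{Proof of Theorem 1}

Let $\Pi_\chi$ be the orthogonal projection onto the sum of the irreducible $H$-subrepresentations of $\pi$ with infinitesimal character $\chi$. There are finitely many equivalence classes $\sigma'$ of these. Hence
$$\Pi_\chi\pi_K=\bigoplus_{\sigma'}\mathcal H_{\sigma'}\otimes\sigma'_L,\eqno(4.1)$$
where $\mathcal H_{\sigma'}$ is a dense subspace of the multiplicity space. In particular $\dim\mathcal H_{\sigma'}=m(\pi,\sigma')$.

\begin{pro}
Let $\chi$ be good for $\mu$.

a) The map $E(\pi_K)\to E(\Pi_\chi\pi_K)$ is injective on the $\chi$-eigenspace.

b) Assume that a power of $\ker\chi$ kills $E(\pi_K)_\chi$. Then $E(\pi_K)_\chi\simeq E(\Pi_\chi\pi_K)$. Moreover, let $\sigma$ be irreducible unitary with infinitesimal character $\chi$ and $E(\sigma_L)\ne0$. Then every $(\h,L)$-map $\pi_K\to\sigma_L$ factors through $\Pi_\chi$.
\end{pro}

\begin{proof}
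Let $w\in C^R(\pi_K)$ represent a $\chi$-eigenvector. By Proposition 1 a), we have $\mathbf B(z-\chi(z))w=0$ for $z\in\cZ(\h)$. The operator $\mathbf B$ is decomposable for the central disintegration of $res_H(\pi)$. Hence $(\chi_{\sigma'}(z)-\chi(z))(\mathbf Bw)_{\sigma'}=0$ for almost every $\sigma'$. It follows that
$$\mathbf Bw=\Pi_\chi\mathbf Bw=\mathbf B\Pi_\chi w .$$
Suppose that the class of $\Pi_\chi w$ is zero. Since $C^{R-1}$ is exact, $\Pi_\chi w=\Pi_\chi d\phi$ for some $\phi\in C^{R-1}(\pi_K)$. Then $\mathbf Bw=\Pi_\chi\mathbf Bd\phi=0$. By Proposition 1 b), the class of $w$ is zero. This proves a).

Under the hypothesis of b), a nonzero submodule of $E(\pi_K)_\chi$ contains the image of a nonzero $\chi$-eigenvector of $E(\pi_K)$. So a) and right exactness give the isomorphism. Let $V$ be the kernel of $\Pi_\chi$ on $\pi_K$. The map $E(V)_\chi\to E(\pi_K)_\chi$ is then zero. If a map $\pi_K\to\sigma_L$ were nonzero on $V$, it would map $V$ onto $\sigma_L$. Then $E(V)_\chi\to E(\pi_K)_\chi\to E(\sigma_L)$ would be onto, a contradiction.
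\end{proof}

We now prove Theorem 1. Let $\delta$ be a $c$-deep type of $Z$ and let $\chi=\chi_\Lambda$. By the Casselman--Osborne theorem, the zero set of the annihilator of $E(\pi_K)$ in $\cZ(\h)$ lies in the image of the set displayed in the theorem. As shown in the proof of Lemma 3, the points of that set above $\chi$ form the orbit $W_\m\Lambda$. They are isolated, so $\chi$ is isolated in the image. Hence a power of $\ker\chi$ kills $E(\pi_K)_\chi$. By (1.2), $E(\sigma_L)\ne0$. Proposition 2 b) and (4.1) identify $\Hom_{\h,L}(\pi_K,\sigma_L)$ with the algebraic dual of $\mathcal H_\sigma$. Both assertions follow. \hfill$\Box$

\section{Analysis of the graded $L$-types}

We treat two cases together. In each of them there are a smooth $K_\C$-variety $\cW$, a projective map $\xi:\cW\to\p$, and an equivariant coherent sheaf $\cF$ without higher cohomology, such that $\gr\pi_K=H^0(\cW,\cF)$ as an $S(\p)$-module.

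\smallskip\noindent
(5.1) In the setting of Theorem 2 we take $\cW=\p$ and $\cF=\gr\pi_K$. Each point of the support lies in a $G_\C$-orbit $\mathcal T\subset\g$.

\smallskip\noindent
(5.2) In the setting of Theorem 3, let $\bar Q$ be the parabolic subgroup opposite to $\q$. Let $\mathcal Q$ be the closed $K_\C$-orbit of the base point of $G_\C/\bar Q$, and $\mathcal N$ its normal bundle. The module $A_\q(\lambda)$ is the space of sections of the local cohomology sheaf of the line bundle $\cL_\lambda$ along $\mathcal Q$ \cite{HMSW}, \cite{Os2}. Filtered by the order of the pole, this sheaf has graded sheaf $\cL_\lambda\otimes\det\mathcal N\otimes S(\mathcal N)$. We let $\cW\subset\mathcal T=T^*(G_\C/\bar Q)$ be the conormal bundle of $\mathcal Q$, and $\cF=\cL_\lambda\otimes\det\mathcal N$. This is the product of the canonical bundle of $\cW$ with $\cL_{\lambda+2\rho(\n\cap\k)}$, which is ample relative to $\xi$. So $\cF$ has no higher cohomology, by relative Kodaira vanishing. This also gives the formula for $\Xi_\pi$ in (0.4).

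\smallskip
In both cases $\mathcal T$ is a Hamiltonian $G_\C$-manifold. It has an involution, compatible with $\theta$ on $G_\C$, which covers $-\theta$ on $\g$ and fixes $\cW\cap\mathcal T$. Hence stabilizers of points of $\cW$ in $\g$ are $\theta$-stable. Let $\Phi:\mathcal T\to\h$ be the moment map of $H_\C$.

\begin{pro}
There are constants $c$ and $b$, which in case (5.2) depend only on $(G,H)$, such that the following holds for $c$-deep $\delta$.

a) The Hilbert series of $\gr E(\pi_K)$ is $(\dim\delta)\,\sM_\delta(t)$.

b) Assume that the $H_\C$-orbits in every $\Phi(\mathcal T)$ have dimension at most $2\dim\u$. Then $E(\pi_K)=0$ when $|\omega'|>b$.
\end{pro}

\begin{proof}
We filter $C^j(\pi_K)$ by the subspaces $C^j(F_{k+j-R}\pi_K)$. By Lemma 1, the graded complex is the Koszul complex $C^\bullet(\gr\pi_K)$. By the same lemma and Weyl's formula, its graded Euler characteristic is $(-1)^R(\dim\delta)\sM_\delta(t)$. So a) follows once we show that this complex is exact in degrees less than $R$.

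Let $\cX=\cW\times L_\C/P=L_\C\times_P\cW$. Let $\mathcal E^j$ be the exterior product of $\cF$ with the homogeneous bundle of fiber $(V_\delta\otimes\Lambda^j\vv)^*$. By Lemma 1, our complex is $V_\delta\otimes R\Gamma(\cX,\mathcal E^\bullet)^{L}$.

We polarize $\cX$ by the rational line bundle with fiber $\C_{-\mu}$ on $L_\C/P$, multiplied in case (5.2) by $\cL_{\lambda+2\rho(\n)}$. Let $\beta$ be a cocharacter of $L_\C$ such that $\lim_{t\to0}\beta(t)x$ exists, and let $-m(x,\beta)$ be the weight of $\beta$ on the polarization at the limit. The instability of $x$ is the supremum of $m(x,\beta)/|\beta|$. The unstable locus has a finite Kempf--Ness stratification. Each stratum has a cocharacter $\beta$ which realizes the instability, and a corresponding locus of $\beta$-fixed points. We use the following fact \cite[\S2]{Te}, \cite[\S3]{HL}: if $\beta$ has only negative weights on an equivariant vector bundle along that locus, then the local cohomology of the bundle along the stratum has no invariants.

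At a $\beta$-fixed point, the weights on $\mathcal E^j$ differ from the weight on the polarization by at most $C(1+|\omega'|)|\beta|$. In case (5.1) this applies to the terms of a finite equivariant free resolution of $\cF$. In case (5.2) the constant $C$ does not depend on $\lambda$. Let $\cX^\circ=L_\C\times_P\cW^\circ$ be the open set where the instability is at most $C(1+|\omega'|)$. Then
$$R\Gamma(\cX,\mathcal E^\bullet)^L=R\Gamma(\cX^\circ,\mathcal E^\bullet)^L .\eqno(5.3)$$

We claim that, for large $c$, no nonzero $e\in\u$ fixes a point $z\in\cW^\circ$. Otherwise we may take $e$ in $\l$ or in $\p$, and complete it to an $\mathfrak{sl}_2$-triple $(e,\beta,f)$ in $\h$ with $\beta\in\l$. The norm $|\beta|$ takes finitely many values. In a finite dimensional $\h$-module, a vector killed by $e$ has only nonnegative $\beta$-weights. This applies to $\xi(z)$, so the limit of $x=(z,P)$ exists. It also applies to the extremal vectors which define the line bundles attached to $\lambda+2\rho(\n)$, to a multiple of $\mu_1$, and to $\zeta$. The lowest weights occurring in these vectors are their contributions to $m(x,\beta)$.

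The contribution of $\zeta$ is at least $1$. Indeed, it is the weight of $\beta$ on the line $\det\u'\subset\Lambda\h$, where $\u'=\lim\Ad\beta(t)\u$. The space $\u'$ is the nilradical of a parabolic subalgebra $\rr'$, and it contains $e$. If the weight were zero, $f$ would also kill this line. The triple would then lie in $\rr'$ and meet the nilpotent ideal $\u'$, which is impossible. By (1.1) we get $m(x,\beta)\ge\epsilon c(1+|\omega'|)$, and the claim follows.

Let $\cW_0=\{z\in\cW^\circ:\xi(z)\perp\vv\}$. Suppose that $e\in\vv$ and that the function $(e,\xi)$ has zero differential at $z$ along the $K_\C$-orbit. Then $[e,\xi(z)]=0$. In case (5.2), if the differential also vanishes along the conormal fiber, then $e$ fixes the base point of $z$, and so it fixes $z$. By the claim, the equations of $\cW_0$ therefore have independent differentials in case (5.2). In case (5.1) they have independent differentials along each $K_\C$-orbit. In that case the map $K_\C\times\cW_0\to\p$ is smooth, so the restriction of equivariant sheaves to $\cW_0$ has no higher Tor.

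In both cases the complex $\mathcal E^\bullet$ on $\cX^\circ$ has cohomology only in degree $R$. Now (5.3) proves a), and it gives
$$\gr E(\pi_K)=V_\delta\otimes\Hom_P\big(V_\delta\otimes\det\vv,\ H^0(\cW_0,\cF|_{\cW_0})\big).\eqno(5.4)$$

We turn to b). Let $\mathcal T_0$ be the set of $z\in\mathcal T$ with $\Phi(z)\in\rr$ whose stabilizer in $\u$ is zero. The $\bar\u$-component of $\Phi$ is the moment map of $U$, so it is a submersion along $\mathcal T_0$. Let $z\in\mathcal T_0$ and let $x$ be the $\m$-component of $\Phi(z)$. Let $\gamma$ be a cocharacter in $\z$ which is positive on $\u$. Given $\bar x\in\bar\u$, we may choose points $z_t\to z$, for $t\to0$, at which the $\bar\u$-component of $\Phi$ is $\Ad\gamma(t)^{-1}\bar x$. Then $\Ad\gamma(t)\Phi(z_t)\to x+\bar x$. So the closure of $\Phi(\mathcal T)$ contains the orbit induced from $M_\C x$, which has dimension $\dim M_\C x+2\dim\u$ \cite{Bo}. The hypothesis forces $x$ to be central in $\m$.

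Thus the Hamiltonians of $[\m,\m]$ vanish on $\mathcal T_0$. Their differentials at $z$ are then combinations of those of $\u$. Hence the stabilizer $\mathfrak s_z$ of $z$ in $[\m,\m]+\u$ projects isomorphically onto $[\m,\m]$. If $z\in\cW_0$ lies in the support of $\cF$, then $z\in\mathcal T_0$ and $\mathfrak s_z$ is $\theta$-stable. After translation by $U_L$ we may assume $\mathfrak s_z\cap\l=[\m,\m]\cap\l$.

In case (5.2), the semisimple algebra $\mathfrak s_z$ acts trivially on the fiber of $\cL_\lambda$. So $[\m,\m]\cap\l$ acts on the fiber of $\cF$ by a weight bounded independently of $\lambda$. For large $|\omega'|$, the sections in (5.4) vanish at every point of the smooth variety $\cW_0$.

In case (5.1), we filter $\cF$ by equivariant subsheaves whose quotients are torsion free on reduced closures of $K_\C$-orbits. Since $K_\C\times\cW_0\to\p$ is smooth, a section of such a quotient over $\cW_0$ is determined by its values in the fibers over the open orbit. These fibers are quotients of fixed finite dimensional $K_\C$-modules, so their weights are bounded. We conclude as before.
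\end{proof}

\section{Proof of Theorems 2 and 3}

\noindent
(6.1) We first verify the hypothesis of Proposition 3 b) in the setting of Theorem 3 a). Let $P_0\subset H_\C$ be a standard parabolic subgroup with Lie algebra $\m_0+\u_0$, and let $\z_0$ be the center of $\m_0$. Let $J\subset\cU(\h)$ be the common annihilator of the irreducible $H_\C$-modules whose highest weight lies in $\z_0^*$.

By the definition of $\m_0$, the ideal $J$ kills the regular functions on the quasi-affine variety $G_\C/[\bar Q,\bar Q]$. So it maps to zero in the differential operators on that variety. Hence $J$ kills $A_\q(\lambda)$, and $\gr J$ vanishes on $\Phi(\mathcal T)$.

In the same way, $\cU(\h)/J$ embeds in the algebra of $\z_0$-invariant differential operators on $H_\C/[\bar P_0,\bar P_0]$. The symbols of these operators are functions on $H_\C\times_{\bar P_0}(\z_0+\bar\u_0)$, which is proper over $\h$. So this algebra is a finitely generated $\cU(\h)$-module whose associated variety lies in $H_\C(\z_0+\bar\u_0)$. The same then holds for its submodule $\cU(\h)/J$. Therefore the orbits in $\Phi(\mathcal T)$ have dimension at most $2\dim\u_0\le2\dim\u$.

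\smallskip\noindent
(6.2) We prove Theorem 2 and Theorem 3 a) together. Let $\sigma=\mathcal R(Z)$. The noncompact simple factors of $M$ act trivially on $Z$, so $\delta$ is irreducible and $\sigma$ is a Zuckerman module. By (1.2), $\dim E(\sigma_L)=\dim\delta$. If $|\omega'|>b$, then $E(\pi_K)=0$. In that case $\pi_K$ has no nonzero map to $\sigma_L$, and the three numbers in the theorem vanish.

Assume $|\omega'|\le b$. Let $b_1$ bound the norms of the weights of $\m\cap\p$. We enlarge $c$ so that Proposition 3 applies to all types $\mu+\omega''$ with $|\omega''|\le b+b_1$. Those with $|\omega''|>b$ do not occur in $H^R(\u,\pi_K)$. Hence the types $\mu+\omega''$ with $|\omega''|\le b$ span an $\m$-submodule.

This submodule has finitely many weights for the maximal torus of $M\cap L$, and that torus contains regular elements of $M$. So the root vectors act nilpotently. Since $M$ has compact center, the submodule is a sum of finite dimensional irreducible modules with bounded highest weights on $[\m,\m]$. Those which contain $\delta$ have highest weight $\omega+\nu$, where $\nu$ is a dominant weight of the noncompact simple factors. Thus $E(\pi_K)$ is a finite sum of eigenspaces for characters $\chi_{\omega+\nu+\rho}$. For large $c$ these characters are good for $\mu$.

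Suppose such an eigenspace is nonzero. By Proposition 2 a), some irreducible unitary $\sigma'$ with this infinitesimal character contains the $L$-type $\omega+2\rho(\vv)$. Parthasarathy's Dirac inequality \cite[Lemma 4.2]{VZ} for this $L$-type gives $|\omega+\nu+\rho|\le|\omega+\rho|$. Hence $\nu=0$, and $\cZ(\h)$ acts on $E(\pi_K)$ by $\chi=\chi_{\omega+\rho}$.

An irreducible unitary representation with infinitesimal character $\chi$ which contains the $L$-type $\omega+2\rho(\vv)$ is equivalent to $\sigma$ \cite[Proposition 6.1]{VZ}. So Proposition 2 b) and (4.1) give
$$E(\pi_K)\simeq\mathcal H_\sigma\otimes E(\sigma_L),\qquad\Hom_{\h,L}(\pi_K,\sigma_L)\simeq\mathcal H_\sigma^* .$$
Proposition 3 a) concludes the proof. \hfill$\Box$

\smallskip\noindent
(6.3) We prove Theorem 3 b). Here every $\theta$-stable Levi subgroup has compact center. For deep $\mu$, the lowest $L$-type of $A_\rr(\mu)$ determines $(\rr,\mu)$ up to conjugacy. So by a) it remains to describe $\pi'$.

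Almost every constituent $\sigma$ of $res_H(\pi)$ is killed by $J$. Its infinitesimal character is therefore $\Lambda=\rho(\m_0)+\nu$ with $\nu\in\z_0^*$. Suppose that $|\RE(\nu,\alpha)|\ge c'$ for all roots $\alpha$ outside $\m_0$, with $c'$ large. We show that $\sigma$ is one of the representations in the Hilbert sum. Choose positive roots so that $\RE\Lambda$ is dominant. Then $\m_0$ is a standard Levi subalgebra and $\RE\Lambda-\rho$ is dominant.

We use Salamanca-Riba's theorem \cite{SR}: an irreducible unitary representation with real infinitesimal character $\Lambda$, where $\Lambda-\rho$ is dominant, is a Zuckerman module. By \cite[Theorem 16.10]{Kn}, $\sigma$ is unitarily induced from a real parabolic subgroup $M_1A_1N_1$, and the inducing representation of $M_1$ has infinitesimal character $\RE\Lambda$. Applying \cite{SR} to $M_1$, we see that $\RE\Lambda$ is a $\theta$-fixed weight of a Cartan subalgebra which contains $\mathfrak a_1$. This weight is regular, so that Cartan subalgebra has no real root. It is therefore compact, and $\mathfrak a_1=0$. Thus $\sigma=A_{\rr'}(\mu)$ with $\Lambda=\mu+\rho$.

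The Levi factor of $\rr'$ lies in $\m_0$, once we transport $\m_0$ to the compact Cartan subalgebra. Let $\rr\supset\rr'$ be the parabolic subalgebra with Levi factor $\m_0$. By induction in stages, $\sigma=\mathcal R(Z)$ for an irreducible $Z$ with the infinitesimal character of $\C_\mu$. We must show that $Z=\C_\mu$.

Let $\alpha$ be a simple root of $\m_0$ and $\varpi$ the corresponding fundamental weight. Let $F$ be the irreducible $\h$-module of lowest weight $-\varpi$. The definition of $J$ shows that the infinitesimal characters in $F\otimes\sigma_L$ have representatives in $\rho(\m_0)+\beta+\z_0^*$, where $\beta$ is a weight of $F$ dominant for $\m_0$. Such a representative has a nonzero bounded inner product with every root of $\m_0$. For large $c'$, fewer roots have this property for $\Lambda-\varpi$: they all lie in $\m_0$, and $\alpha$ is not one of them. So translation to the wall of $\alpha$ kills $\sigma$.

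Translation commutes with $\mathcal R$, and $\mathcal R$ kills no nonzero module in the good range \cite[Ch.~VII, VIII]{KV}. Hence $Z$ is killed by translation to every wall of $\m_0$. So $Z$ is finite dimensional, and $Z=\C_\mu$. For large $c'$ the character $\mu$ is $c$-deep. \hfill$\Box$

\section{An example}

Let $G=SO_0(p,q)$ and $H=SO_0(p-1,q)$, with $p\ge2r+2$ and $q\ge2$. Let $\q$ and $\rr$ have Levi subgroups $\mathbb T^r\times SO_0(p-2r,q)$ and $\mathbb T^r\times SO_0(p-1-2r,q)$. Then $\n\cap\p\simeq\vv\simeq\C^r\otimes\C^q$. The classical branching rule shows that $\m_0$ is conjugate to $\m$. The modules $A_\rr(\mu)$ are not tempered.

Write $V_\kappa$ for the irreducible $GL_r$-module of highest weight $\kappa$, and $\mathbf q=(q,\dots,q)$. The space $\gr_kA_\q(\lambda)$ is obtained from $V_{\lambda+\mathbf q}\otimes S^k(\C^r\otimes\C^q)$ by replacing each $V_\kappa$ with the $SO(p)$-module of highest weight $\kappa$. For highest weights with nonnegative entries, restriction to $SO(p-1)$ follows the same interlacing rule as the tensor product with $S((\C^r)^*)$. The factor $\prod(1-te^\alpha)$ cancels the symmetric algebra of $\C^r\otimes\C^q$. So, for deep $\mu$, the series $\sM_\mu(t)$ is the multiplicity of $V_{\mu+\mathbf q}$ in $V_{\lambda+\mathbf q}\otimes S((\C^r)^*)$. Theorem 3 a) gives
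$$m(A_\q(\lambda),A_\rr(\mu))=\begin{cases}1&\text{if }\lambda_1\ge\mu_1\ge\lambda_2\ge\dots\ge\lambda_r\ge\mu_r,\\0&\text{otherwise.}\end{cases}$$
For $r=1$ this agrees with the branching law of \cite{Ko2}, which was obtained by analysis on hyperboloids.

\end{document}
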